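# Counterexamples to the Thomas–Yau conjecture on Lagrangian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thomas and Yau conjectured that the mean curvature flow of a flow-stable Lagrangian exists for all time and converges to a special Lagrangian. We disprove this in every complex dimension $m\ge2$, for open sets of embedded almost calibrated initial data, including spheres. In fact, every closed connected embedded almost calibrated Lagrangian has an almost calibrated Hamiltonian deformation, supported in an arbitrarily small ball, whose flow becomes singular in finite time. Surgeries at or after the first singular time cannot restore long-time existence.

## 1. Introduction

### 1.1 The conjecture and previous results

A *Calabi–Yau manifold* will be a complete Kähler manifold $(M,g,J,\omega)$ of complex dimension $m$ with a parallel $(m,0)$-form $\Omega$, normalised so that $\Omega|_L=e^{i\theta}d\mu$ on oriented Lagrangians $L$. A *grading* is a continuous real-valued choice of $\theta$. A closed graded Lagrangian is *almost calibrated* if $\sup\theta-\inf\theta<\pi$. In that case $Z(L)=\int_L\Omega$ is nonzero and has an argument $\phi(L)\in[\inf\theta,\sup\theta]$.

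We use the definition of Thomas and Yau [TY, §7], as formulated by Neves [N]. An almost calibrated $L$ is *flow-stable* if one of the following conditions holds for all graded connected sums $L_1\# L_2$ of almost calibrated Lagrangians that are Hamiltonian isotopic to $L$:

- **(S1)** the closed interval with endpoints $\phi(L_1),\phi(L_2)$ is not contained in $(\inf_L\theta,\sup_L\theta)$;
- **(S2)** $\operatorname{vol}(L)\le |Z(L_1)|+|Z(L_2)|$.

**Thomas–Yau conjecture** [TY, Conjecture 7.3]. *The mean curvature flow of a flow-stable Lagrangian exists for all time and converges to a special Lagrangian in its Hamiltonian isotopy class.*

The closest previous results are the following.

- Neves [N] found finite-time singularities in every Hamiltonian isotopy class of embedded Lagrangians in a compact Calabi–Yau surface. His examples are not almost calibrated, so they do not contradict the conjecture.
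- Joyce [J, Introduction] expected counterexamples but knew of none. He proposed a flow with surgeries. He also predicted that Lagrangians with obstructed Floer cohomology can form singularities past which no surgery continues the flow.
- Lotay and Oliveira [LO] proved a version of the conjecture for circle-invariant Lagrangians in Gibbons–Hawking spaces.
- Lotay, Schulze and Székelyhidi [LSS] showed that a rational graded flow of surfaces can be continued through neck pinches. They also showed that a flow-stable $2$-sphere cannot form one.
- Su, Tsai and Wood [STW] constructed infinite-time singularities in the borderline semistable case.
- Székelyhidi [Sz] constructed open sets of finite-time neck pinches in a compact Calabi–Yau surface. His initial data have arbitrarily small angle oscillation and are Hamiltonian isotopic to a special Lagrangian. By [LSS], this mechanism is unavailable for flow-stable spheres.
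- Stolarski and Su [SS] constructed noncompact equivariant almost calibrated finite-time singularities with precise rates.

### 1.2 Results

For a closed immersed graded Lagrangian $F:L\to M$, let $\nu(L)$ be the push-forward of its volume measure under $(F,\theta):L\to M\times\mathbb R$.

**Definition.** A *flow with surgeries* on $[t_1,t_2]$ is a weakly continuous family of finite measures $\nu_t$, supported in one compact subset of $M\times\mathbb R$, with the following property. On each component of the complement of some closed countable set of times, $\nu_t=\nu(L_t)$ for a smooth mean curvature flow of closed immersed graded Lagrangians. It *starts from* $L$ if $\nu_{t_1}=\nu(L)$.

The topology may change at the exceptional times. For instance, necks may pinch or open, and components may shrink to points.

We say that the flow of $L$ **breaks down by time $t_2$** if, for some $t_1\in(0,t_2)$, it is smooth on $[0,t_1]$ but no flow with surgeries on $[t_1,t_2]$ starts from $L_{t_1}$. The second fundamental form then blows up at some time $T\in(t_1,t_2]$. Moreover, no surgeries performed from time $t_1$ onwards can carry the flow to time $t_2$.

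**Theorem A.** *Let $M$ be a Calabi–Yau manifold of dimension $m\ge2$. Let $L\subset M$ be a closed embedded graded Lagrangian with $|\theta|<\pi/2$, let $p\in L$ satisfy $\theta(p)=0$, and let $\delta>0$. There is a Hamiltonian isotopy, supported in $B_\delta(p)$, which moves $L$ through Lagrangians with $|\theta|<\pi/2$ to a Lagrangian $L'$ such that:*

1. *$|\operatorname{vol}(L')-\operatorname{vol}(L)|<\delta$;*
2. *the flow of every Lagrangian sufficiently $C^\infty$-close to $L'$ breaks down by time $\delta$.*

After multiplying $\Omega$ by a unit complex number, the theorem applies to every closed connected embedded almost calibrated Lagrangian. Take $p$ where $\theta$ equals the midpoint of its range.

**Corollary B.** *The Thomas–Yau conjecture is false in every dimension $m\ge 2$, even for generic initial data. In each of the following cases there is a nonempty $C^\infty$-open set of embedded almost calibrated Lagrangians that satisfy both* (S1) *and* (S2) *and whose flows break down in finite time:*

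- *(a) tori in the flat torus $\mathbb C^m/\mathbb Z[i]^m$;*
- *(b) spheres in $T^*S^m$ with the Stenzel metric;*
- *(c) spheres in a projective K3 surface;*
- *(d) copies of $S^2\times S^1$ in a compact simply connected Calabi–Yau threefold.*

*In (a)–(c) the open set contains Hamiltonian deformations of a smooth special Lagrangian.*

No smallness assumption on the angle that depends only on $M$ and the homology class repairs the conjecture.

**Theorem C.** *There are a Ricci-flat K3 surface and a homology class with the following property. For every $\delta>0$, the class contains an embedded Lagrangian with $|\theta|<\delta$ that satisfies* (S1) *and* (S2) *and is Hamiltonian isotopic to a special Lagrangian. Its flow, and the flow of every sufficiently $C^\infty$-close Lagrangian, breaks down by time $\delta$.*

These results concern the flow. They do not contradict the expected equivalence between stability and the existence of special Lagrangians. Nor do they contradict Joyce's programme, which allows necks to be opened while the immersed flow is still smooth. They show that some such intervention, strictly before the first singular time, is necessary even for embedded flow-stable spheres. We do not identify the tangent flows, although in case (c) they cannot be neck pinches, by [LSS].

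### 1.3 Outline

Write $z_j=x_j+iy_j$. Suppose a graded Lagrangian surface in $\mathbb C^2$ agrees, outside a compact set, with the end $|x|\to\infty$ of the special Lagrangian
$$(y_1-iy_2)^2(x_1+ix_2)=1 .$$
Stokes' theorem shows that $\int y_1\sin\theta$ is a nonzero constant determined by this end. Along the flow, however, $\int|\theta|$ should not increase and $\sup|y_1|$ should decay to zero, because $\theta$ and $y_1$ solve the heat equation. So the flow cannot last forever. Section 2 proves a local, quantitative version of this argument. The integral is one of the moment conditions of Fu [F]; compare Solomon's functional [So].

The surfaces to which we apply this obstruction have double points. In Section 3 we produce one by flowing an *embedded* surface for a short time. That surface is a corrugated two-valued graph, built by the averaging idea of convex integration [G]. The flow erases the corrugations, and the two sheets pass through each other.

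Sections 4 and 5 insert this model into a given Lagrangian at a small scale, as in [N], while keeping $|\theta|<\pi/2$. Section 6 verifies flow-stability.

## 2. An inequality forced by existence of the flow

We write $D$ for the ambient connection and $\nabla,\Delta$ for the intrinsic operators. Along a smooth graded Lagrangian mean curvature flow,
$$H=J\nabla\theta,\qquad \partial_t\theta=\Delta\theta,\qquad \partial_t\,d\mu=-|\nabla\theta|^2d\mu .$$
An ambient function $f(z,t)$ satisfies $(\partial_t-\Delta)f=f_t-\operatorname{tr}_LD^2f$.

**Lemma 2.1.** *For a smooth ambient function $f$ and a closed graded flow $L_t$ with local orthonormal frame $e_i$,*
$$\frac d{dt}\int_{L_t}f\sin\theta=\int_{L_t}f_t\sin\theta+\int_{L_t}\theta\sum_iD^2f\big(e_i,\ \cos\theta\,e_i-\sin\theta\,Je_i\big).$$

*Proof.* We have $\partial_t(\sin\theta\,d\mu)=\Delta(\sin\theta)\,d\mu$. Put $W=\cos\theta\,Df+\sin\theta\,JDf$. The left side minus $\int f_t\sin\theta$ equals
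$$\int\sin\theta\,\langle Df,J\nabla\theta\rangle-\cos\theta\,\langle Df,\nabla\theta\rangle=-\int\langle W,\nabla\theta\rangle=\int\theta\operatorname{div}W^\top .$$
Now $\operatorname{div}W^\top=\sum_i\langle D_{e_i}W,e_i\rangle+\langle W,H\rangle$. The terms of the sum in which $\theta$ is differentiated add up to $\langle JW,\nabla\theta\rangle=-\langle W,H\rangle$. The remaining terms give the formula. ∎

**Rescaled coordinates.** Fix $p\in M$ and a Darboux chart $\Upsilon$ at $p$ whose differential at $0$ preserves the Calabi–Yau structure. Given $\lambda_k\to\infty$ and $c_k\to0$ in $\mathbb C^m$, let $M_k=(M,\lambda_k^2g,\lambda_k^m\Omega)$, with coordinates $z\mapsto\Upsilon(c_k+z/\lambda_k)$. In these coordinates the structures of $M_k$ converge to the standard one, smoothly on compact sets.

Write $z=(z',z'')\in\mathbb C^2\times\mathbb C^{m-2}$. Fix a smooth function $\chi$ on $\mathbb C^2$, supported in $B_1$ and equal to $1$ on $B_{1/2}$.

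Let $S\subset\mathbb C^2$ be a properly immersed graded Lagrangian surface. Suppose that $0<a\le b$ and $\beta>0$ satisfy
$$\sup_S|\theta|\le b,\qquad \int_S(|\theta|-\beta)_+\le a. \tag{2.1}$$
Define the following quantities, which we assume are finite:
$$V=\int_Se^{-|z'|^2/8},\qquad Y^2=\int_Sy_1^2\,e^{-|z'|^2/8},\qquad E^2=a^2\Big(1+\log\frac ba\Big)+\beta^2V .$$

**Proposition 2.2.** *Let $L^k\subset M_k$ be closed immersed graded Lagrangians with $|\theta|\le\pi/2$. Suppose that in the rescaled coordinates they converge, with their gradings, to $S\times\mathbb R^{m-2}$, smoothly on compact subsets of $\mathbb C^m$. If each $L^k$ starts a flow with surgeries on $[0,1]$, then*
$$\Big|\int_S\chi\,y_1\sin\theta\Big|\le C_m\,E\,(E+Y), \tag{2.2}$$
*where $C_m$ depends only on $m$ and the fixed cutoff.*

*Proof.* Every quantity that we differentiate is the integral of a continuous function of $(z,\theta,t)$ against $\nu_t$, so it is continuous in $t$. A continuous function that is locally nonincreasing off a closed countable set is nonincreasing. Hence all our differential inequalities may be integrated across the surgery times. For example, $\int(|\theta|-\pi/2)_+$ is nonincreasing, so the bound $|\theta|\le\pi/2$ persists.

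Below, $L^k_t$ is the flow at a nonexceptional time, $C$ depends only on $m$, and $o(1)$ refers to $k\to\infty$.

*Step 1: localisation.* Put $q=|z|^2+(2m+1)t$. Uniformly on compact sets,
$$(\partial_t-\Delta)q=1+o(1),\qquad(\partial_t-\Delta)y_1=o(1).$$
Let $h$ be one of the functions $1$, $|y_1|$, $|\theta|-\beta$. For small $\kappa>0$ put $h_\kappa=(h-\kappa q)_+$. This vanishes outside a ball depending only on $\kappa$, so we extend it by zero outside the chart. For large $k$, both $h_\kappa$ and $h_\kappa^2$ are weak subsolutions of the heat equation on $L^k_t$.

Embed a neighbourhood of $p$ isometrically in a Euclidean space. After dilation by $\lambda_k$ and a rigid motion, the rescaled charts converge to a linear isometric inclusion of $\mathbb C^m$. The flows become Euclidean mean curvature flows with a forcing term $O(\lambda_k^{-1})$. Let $\rho_{z_0,t_0}$ be the $m$-dimensional backward heat kernel. Huisken's monotonicity formula with forcing ([H], [N, Lemma 2.1]) says that
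$$t\longmapsto e^{-\epsilon_kt}\int_{L^k_t}h_\kappa^j\,\rho_{z_0,t_0}\qquad(j=1,2,\ \ t<t_0) \tag{2.3}$$
is nonincreasing, with $\epsilon_k\to0$. Take $(z_0,t_0)=(0,2)$ and integrate out the factor $\mathbb R^{m-2}$ at time $0$. This gives
$$\limsup_k\ \sup_t\int_{L^k_t\cap B_3}h_\kappa^j\le C\int_Sh_+^j\,e^{-|z'|^2/8}. \tag{2.4}$$
With $h=1$ we obtain $\operatorname{vol}(L^k_t\cap B_3)\le CV+o(1)$. With $h=|y_1|$ and $\kappa\to0$ we obtain
$$\limsup_k\ \sup_t\int_{L^k_t\cap B_3}y_1^2\le CY^2. \tag{2.5}$$

*Step 2: the angle.* Take $h=|\theta|-\beta$. The maximum principle gives $h_\kappa\le b+o(1)$. Fix $t>0$ that is nonexceptional for all $k$, and centre (2.3) at points of $L^k_t\cap B_3$, with $t_0=t$. Integrating out $\mathbb R^{m-2}$ leaves a two-dimensional heat kernel, which is at most $1/(4\pi t)$. So (2.1) gives
$$\limsup_k\ \sup_{L^k_t\cap B_3}h_\kappa\le\min(b,\ a/t).$$
Combine this with (2.4) for $j=1$ and the reverse Fatou lemma:
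$$\limsup_k\int_0^1\!\!\int_{L^k_t\cap B_3}h_\kappa^2\le Ca\int_0^1\min(b,a/t)\,dt=Ca^2\Big(1+\log\frac ba\Big).$$
On $B_3$ we have $|\theta|\le h_\kappa+\beta+C\kappa$. Letting $\kappa\to0$ gives
$$\limsup_k\int_0^1\!\!\int_{L^k_t\cap B_3}\theta^2\le CE^2. \tag{2.6}$$

*Step 3: the gradient of $y_1$.* Let $\xi\in C_c^\infty(B_3)$ equal $1$ on $B_2$. Since $|(\partial_t-\Delta)\xi^2|\le C$,
$$\frac d{dt}\int\xi^2y_1^2\le\int(\partial_t-\Delta)(\xi^2y_1^2)\le-\int\xi^2|\nabla y_1|^2+C\int_{L_t^k\cap B_3}y_1^2+o(1).$$
By (2.5),
$$\limsup_k\int_0^1\!\!\int_{L^k_t\cap B_2}|\nabla y_1|^2\le CY^2. \tag{2.7}$$

*Step 4: conclusion.* Let $\chi''\ge0$ be a fixed cutoff supported in the unit ball of $\mathbb C^{m-2}$, with $\chi''(0)=1$. Apply Lemma 2.1 to $f=(1-t)\chi(z')\chi''(z'')\,y_1$. This function is supported in $B_2$ and satisfies
$$|f_t|+|\operatorname{tr}_LD^2f|\le C(|y_1|+|\nabla y_1|)+o(1),\qquad |D^2f|\le C.$$
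Integrating over $[0,1]$ gives
$$\Big|\int_{L^k}\chi\chi''y_1\sin\theta\Big|\le C\int_0^1\!\!\int_{L^k_t\cap B_2}|\theta|\,\big(|y_1|+|\nabla y_1|+|\theta|\big)+o(1).$$
The left side converges to a fixed positive multiple of the left side of (2.2). The Cauchy–Schwarz inequality and (2.5)–(2.7) finish the proof. ∎

## 3. An embedded surface whose flow violates the inequality

**Proposition 3.1.** *Given $m\ge2$ and $\delta\in(0,1)$, there are $t_1\in(0,1)$ and an isotopy $P_s$, $0\le s\le1$, of proper Lagrangian embeddings of $\mathbb R^2$ in $\mathbb C^2$, stationary outside a compact set, with the following properties.*

1. *$P_0$ is the special Lagrangian parabola $\{x_1+ix_2=\Lambda(y_1-iy_2)^2\}$ for some $\Lambda>0$, and $|\theta|<\delta$ on every $P_s$.*
2. *Each $P_s$ has a smooth mean curvature flow by proper Lagrangian immersions on $[0,t_1]$. Its second fundamental form is bounded uniformly in $s$ and $t$.*
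3. *The time-$t_1$ slice $S$ of the flow of $P_1$ violates (2.2), for some $a,b,\beta$ satisfying (2.1).*

The construction has a small parameter $\varepsilon$, chosen first, and a large integer $n$. Put
$$N=\varepsilon^{-3},\qquad\eta=n^{-5},\qquad t_1=1/n .$$

### 3.1 Corrugated two-valued graphs

Let $\Sigma^*$ be the connected double cover of $\mathbb R^2\setminus\{0\}$, with its flat metric and polar coordinates $r>0$, $\varphi\in\mathbb R/4\pi\mathbb Z$. Adding a point over the origin gives a plane $\Sigma$, with coordinate $r^{1/2}e^{i\varphi/2}$.

A function $u$ on $\Sigma^*$ defines an immersed Lagrangian $\Gamma(u)=\{x+iDu(x)\}$, with angle $\operatorname{tr}\arctan D^2u$. If $u$ is odd under $\varphi\mapsto\varphi+2\pi$, the two points over $x$ are $x\pm iDu$. In that case $\Gamma(u)$ is embedded exactly when $u$ has no critical points.

Let $u_*=r^{3/2}\cos(3\varphi/2)$, which is harmonic. On $\Gamma(\eta u_*)$ we have $\theta=0$ and $y_1-iy_2=\frac32\eta\,r^{1/2}e^{i\varphi/2}$. Adding the origin gives the smooth parabola $P_0$ with $\Lambda=4/(9\eta^2)$. Whenever a potential equals a positive multiple of $u_*$ near $r=0$, we add this point to its graph without comment.

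Let $\langle\cdot\rangle$ denote the mean over $\tau\in\mathbb R/2\pi\mathbb Z$. Let $j_0$ be the first positive zero of the Bessel function $J_0(t)=\langle e^{it\sin\tau}\rangle$, and put $\psi_0=j_0\sin\tau$. The map
$$(\alpha_1,\alpha_2)\longmapsto\big\langle\exp i(\psi_0+\alpha_1\sin\psi_0+\alpha_2\cos\psi_0)\big\rangle\in\mathbb C$$
vanishes at the origin. Its partial derivatives there are $-\langle\sin^2\psi_0\rangle$ and $i\langle\cos^2\psi_0\rangle$. By the inverse function theorem there are $c>0$ and a smooth real function $\psi(\zeta,\tau)$, defined for complex $|\zeta|\le c$, such that
$$\psi(0,\cdot)=\psi_0,\qquad\langle e^{i\psi(\zeta,\cdot)}\rangle=\zeta,\qquad c\,|D_\zeta\psi|\le1 .$$
The last condition is arranged by decreasing $c$.

Choose smooth functions $\chi_1(r),\chi_2(r)$ with values in $[0,1]$ such that:

- $\chi_1$ is supported in $[\varepsilon,4N]$ and equals $1$ on $[2\varepsilon,3N]$;
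- $\chi_2$ is supported in $[2\varepsilon,3N]$ and equals $1$ on $[3\varepsilon,2N]$;
- $|r^j\chi_i^{(j)}|\le C_j$, independently of $\varepsilon$.

Define
$$\zeta(r,\varphi)=c\,\varepsilon\,\chi_2(r)\,r^{-1}e^{-i\varphi},\qquad\Psi(r,\varphi,\tau)=\chi_1(r)\,\psi(\zeta(r,\varphi),\tau),$$
$$u_s=r^{3/2}\cos\Big(\tfrac32\varphi+s\,\Psi(r,\varphi,nr)\Big),\qquad P_s=\Gamma(\eta u_s).$$
Each $u_s$ is odd and equals $u_*$ outside $\{\varepsilon\le r\le4N\}$.

We have $|\partial_\varphi\Psi|\le1$. Hence $\partial_\varphi u_s$ vanishes only where the sine of the bracket vanishes. At such points $\partial_ru_s=\pm\frac32r^{1/2}\neq0$. So every $P_s$ is embedded. Also $|\theta|\le C_\varepsilon\eta n^2$ on $P_s$. This proves (1) for large $n$.

The mean of $e^{i\Psi}$ is $J_0(j_0\chi_1)+\zeta$. Indeed, where $\chi_1\ne1$ we have $\zeta=0$, and where $\chi_1=1$ the first term vanishes. Averaging $u_1$ over the fast variable therefore gives
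$$U=J_0(j_0\chi_1)\,r^{3/2}\cos\tfrac{3\varphi}2+c\,\varepsilon\,\chi_2\,r^{1/2}\cos\tfrac\varphi2 .$$
Thus $U=u_*$ for $r\le\varepsilon$ and for $r\ge4N$. On $3\varepsilon\le r\le2N$, $U$ is the harmonic function $c\varepsilon r^{1/2}\cos(\varphi/2)$. With $C$ independent of $\varepsilon$,
$$|\Delta U|\le C\varepsilon^{-1/2}\,\mathbf 1_{\{\varepsilon\le r\le3\varepsilon\}}+C\varepsilon^{3/2}\,\mathbf 1_{\{2N\le r\le4N\}},\qquad\int_{\Sigma^*}|DU|^2e^{-r^2/8}\le C\varepsilon^2. \tag{3.1}$$
The second bound follows from $|DU|\le C\varepsilon r^{-1/2}$ for $r\le2N$ and $|DU|\le Cr^{1/2}$ everywhere.

Finally,
$$\partial_1U\,\Delta U=\operatorname{div}\big(\partial_1U\,DU-\tfrac12|DU|^2e_1\big).$$
The flux of this field through small circles tends to zero. On $r=1/4$ its radial component is
$$\frac{c^2\varepsilon^2}{4r}\Big(\cos^2\frac\varphi2-\frac12\cos\varphi\Big)=\frac{c^2\varepsilon^2}{8r}.$$
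Integrating over $\varphi\in[0,4\pi]$ gives
$$\int_{\{r\le1/4\}}\partial_1U\,\Delta U=\frac\pi2c^2\varepsilon^2. \tag{3.2}$$

### 3.2 The flow up to time $1/n$

In this subsection constants may depend on $\varepsilon$, but not on $n$ or $s$. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-j})$ for every $j$. The norms $\|\cdot\|_\alpha$ and $\|\cdot\|_{2+\alpha}$ are parabolic Hölder norms with $\alpha=1/2$.

*Step 1: solve on an annulus.* Let $\mathcal A=\{\varepsilon/4\le r\le8N\}\subset\Sigma^*$. The graph $\Gamma(\eta(u_*+v))$ moves by mean curvature, up to reparametrisation, if
$$v_t=\eta^{-1}\operatorname{tr}\arctan\big(\eta D^2(u_*+v)\big)=:\Delta v+\mathcal N(v). \tag{3.3}$$
We solve this on $\mathcal A\times[0,1/n]$ with zero boundary values and initial value $v_0=u_s-u_*$. The compatibility conditions hold because $v_0$ vanishes near $\partial\mathcal A$ and $\mathcal N(0)=0$.

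Let $e^{t\Delta}$ be the Dirichlet heat semigroup of $\mathcal A$. Schauder estimates give $\|e^{t\Delta}v_0\|_{2+\alpha}\le Cn^3$. Consider the functions with initial value $v_0$ that lie within distance $1$ of $e^{t\Delta}v_0$ in this norm. The function $\operatorname{tr}\arctan B-\operatorname{tr}B$ vanishes to third order at $B=0$. So on this set
$$\|\mathcal N(v)\|_\alpha\le C\eta^2n^9=C/n,$$
and $\mathcal N$ has Lipschitz constant at most $C\eta^2n^6$. The contraction principle gives a solution with
$$\|v-e^{t\Delta}v_0\|_{2+\alpha}\le C/n. \tag{3.4}$$

Since $0$ solves (3.3), we can also write $v_t=a^{ij}v_{ij}$, where $\frac12I\le(a^{ij})\le I$ and $\|a^{ij}\|_\alpha\le C$. For large $n$, the functions
$$C\exp\big(\sqrt n\,(r-\varepsilon)+2nt\big),\qquad C\exp\big(\sqrt n\,(4N-r)+2nt\big)$$
are supersolutions of this linear equation. Both dominate $|v_0|$ at $t=0$, so both dominate $|v|$.

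Fix a cutoff $\xi(r)$, supported in the interior of $\mathcal A$ and equal to $1$ on $[\varepsilon/2,5N]$. The barriers and local Schauder estimates show that $\|v\|_{2+\alpha}=O(n^{-\infty})$ on the closure of $\{0<\xi<1\}$. Hence $\tilde v=\xi v$, extended by zero, has initial value $v_0$ and solves (3.3) up to an error whose $\|\cdot\|_\alpha$-norm is $O(n^{-\infty})$.

*Step 2: correct the error.* Dilate $\mathbb C^2$ by $\eta^{-2}$. The approximate flow becomes $\Gamma(u_*+\hat v)$, where
$$\hat v(x,t)=\eta^{-3}\tilde v(\eta^2x,\eta^4t),\qquad0\le t\le T=n^{19}.$$
For large $n$, $\hat v$ is supported in $\{r>3\}$, and $\|D^2\hat v\|_\alpha\le Cn^{-2}$.

We now work over the fixed parabola $\Gamma(u_*)$. Give $\Sigma$ a fixed metric that equals the flat one on $\{r\ge1\}$. By the relative Weinstein theorem, the parametrisation of $\Gamma(u_*)$ extends to a symplectic immersion $\Phi$ of a neighbourhood of the zero section of $T^*\Sigma$, given over $\{r\ge1\}$ by
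$$\Phi(x,\upsilon)=x+i(Du_*+\upsilon).$$
Over $\{r>2\}$ we use this formula on the entire fibres.

Let $w$ be a function on $\Sigma$ that is $C^2$-small on $\{r\le 3\}$, and let $\Theta(w)$ be the Lagrangian angle of $\Phi\circ dw$. A solution of $w_t=\Theta(w)$ gives a mean curvature flow up to reparametrisation [STW, Lemma 4.1]. On $\{r\ge 1\}$ we have $\Theta(w)=\operatorname{tr}\arctan D^2(u_*+w)$.

The operator $\Theta$ involves only first and second derivatives of $w$. So its linearisation $\mathcal L$ at $\hat v$ has no zeroth-order term. On $\{r\le3\}$, $\mathcal L$ is the Laplacian of the parabola [STW, Lemma 5.1]. Together with the explicit formula on $\{r\ge1\}$, this shows that $\mathcal L$ is uniformly elliptic with uniformly Hölder coefficients. The maximum principle and Schauder estimates on unit cylinders then show that the solution of $w_t-\mathcal Lw=f$, $w(0)=0$, on $\Sigma\times[0,T]$ satisfies
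$$\|w\|_{2+\alpha}\le C(1+T)\|f\|_\alpha .$$
For small $w,w'$, the remainder $\mathcal Q(w)=\Theta(\hat v+w)-\Theta(\hat v)-\mathcal Lw$ satisfies
$$\|\mathcal Q(w)-\mathcal Q(w')\|_\alpha\le C\big(\|w\|_{2+\alpha}+\|w'\|_{2+\alpha}\big)\|w-w'\|_{2+\alpha}.$$
The error $\hat v_t-\Theta(\hat v)$ is $O(n^{-\infty})$, whereas $T$ is polynomial in $n$. A second contraction argument therefore gives an exact solution $\hat v+w$ with
$$w(0)=0,\qquad\|w\|_{2+\alpha}=O(n^{-\infty}). \tag{3.5}$$
The initial value is smooth and compactly supported. Differentiating the equation thus bounds all higher derivatives, uniformly in $s$ and $t$ for fixed $n$. Scaling back proves (2).

*Step 3: the corrugations disappear.* Let $s=1$. Then $v_0=(U-u_*)+g_n$, where $g_n(x)=G(x,nr)$. The function $G(x,\tau)$ is smooth, is supported over the interior of $\mathcal A$, and has mean zero in $\tau$. If $G_1$ is its mean-zero $\tau$-primitive, then
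$$G(x,nr)=n^{-1}\big[\partial_r\big(G_1(x,nr)\big)-(\partial_rG_1)(x,nr)\big].$$
Repeated integration by parts gives $|\int g_nf|\le C_jn^{-j}\|f\|_{H^j(\mathcal A)}$ for all $j$.

For $t\le1$ the semigroup maps $L^2$ to $H^j$ with norm at most $C_jt^{-j/2}$. By duality, $\|e^{\Delta/(2n)}g_n\|_{L^2}\le C_jn^{-j/2}$. Applying the semigroup once more gives $\|e^{\Delta/n}g_n\|_{C^2}=O(n^{-\infty})$. Moreover, $e^{\Delta/n}(U-u_*)\to U-u_*$ in $C^2$. By (3.4),
$$U_n:=u_*+\tilde v(\cdot,1/n)\longrightarrow U\ \text{ in }C^2(\mathcal A),\qquad U_n=U=u_*\ \text{ off }\mathcal A. \tag{3.6}$$

### 3.3 The inequality fails

By (3.5), the surfaces $S$ and $\Gamma(\eta U_n)$ are both parametrised by $\Sigma$. At corresponding points their positions and angles differ by $O(n^{-\infty})$, and the ratio of their area elements is $1+O(n^{-\infty})$, uniformly on $\Sigma$.

On $\Gamma(\eta U_n)$ we have $y=\eta DU_n$. By (3.6), as $n\to\infty$:

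- over $\mathcal A$, $\theta=\eta(\Delta U+o(1))$ and $d\mu=(1+o(1))\,dx$;
- elsewhere, $\theta=0$ and $d\mu=\big(1+\frac{9\eta^2}{16r}\big)dx$.

Now let $C$ denote constants independent of both $\varepsilon$ and $n$, and take $n$ large depending on $\varepsilon$. By (3.1), the surface $S$ satisfies (2.1) with
$$b=C\eta\varepsilon^{-1/2},\qquad\beta=C\eta\varepsilon^{3/2},\qquad a=C\varepsilon^2b .$$
Indeed, $|\theta|$ can exceed $\beta$ only over $\{\varepsilon\le r\le3\varepsilon\}$. We also have $V\le C$ and $Y\le C\eta\varepsilon$. Hence $E\le C\eta\,\varepsilon^{3/2}|\log\varepsilon|^{1/2}$, and
$$E(E+Y)\le C\eta^2\varepsilon^{5/2}|\log\varepsilon|^{1/2}.$$
On the other hand, (3.1) and (3.2) give
$$\int_S\chi\,y_1\sin\theta=\eta^2\Big(\frac\pi2c^2\varepsilon^2+o(1)\Big)\ge c^2\eta^2\varepsilon^2 .$$
Choose $\varepsilon$ so small that $C_mC\,\varepsilon^{1/2}|\log\varepsilon|^{1/2}<c^2$, and then choose $n$ large. This proves (3) and completes the proof of Proposition 3.1. ∎

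## 4. Transferring the breakdown to closed Lagrangians

Fix $P_s$, $t_1$ and $S$ as in Proposition 3.1. Constants may now depend on them. We use two standard facts about mean curvature flow.

First, suppose that the ambient geometry is uniformly bounded, that $|A|$ is uniformly bounded along a sequence of flows, and that each $|\nabla^jA|$ is uniformly bounded initially. Then each $|\nabla^jA|$ stays uniformly bounded on bounded time intervals, and the flows extend with uniform bounds for a definite further time. Pointed subsequences converge smoothly to complete immersed flows.

Second, a complete immersed mean curvature flow in Euclidean space with bounded second fundamental form is determined by its initial immersion [CY, Theorem 1.1].

**Proposition 4.1.** *Let $L_k\subset M_k$ be closed graded Lagrangians with $|\theta|<\pi/2$, lying in a fixed compact subset of $M$. Suppose that:*

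- **(H1)** *for each $j\ge0$, $|\nabla^jA|$ is bounded on $L_k$ uniformly in $k$;*
- **(H2)** *every pointed subsequential limit of the immersions $L_k\to M_k$ is either minimal or congruent to some $P_s\times\mathbb R^{m-2}$;*
- **(H3)** *in the rescaled coordinates, $L_k\to P_1\times\mathbb R^{m-2}$ smoothly on compact sets, with multiplicity one.*

*Then, for all large $k$, the flow in $M_k$ of every Lagrangian in some $C^\infty$-neighbourhood of $L_k$ breaks down by time $2$.*

*Proof.* Suppose not. Pass to a subsequence, and replace each $L_k$ by a Lagrangian whose flow does not break down by time $2$. We choose the replacements so close to $L_k$ that all the hypotheses still hold.

Let $K>0$ bound $|A|$ on all the $L_k$ and on all the flows in Proposition 3.1(2). We claim that for large $k$ the flow of $L_k$ is smooth on $[0,t_1]$, with $|A|<2K$.

Otherwise, along a subsequence, there is a first time $T_k\le t_1$ at which $|A|=2K$ at some point. Take a pointed limit based at these points. It is a complete flow in $\mathbb C^m$ with bounded curvature, and it attains $|A|=2K$ at some time in $[0,t_1]$. By (H2) and uniqueness, it is either static or the product of $\mathbb R^{m-2}$ with the flow of some $P_s$. In both cases $|A|\le K$ on that interval. This contradiction proves the claim.

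By (H3) and uniqueness, the flows based near the origin converge smoothly to the flow of $P_1\times\mathbb R^{m-2}$. Their speeds are uniformly bounded. So the part of a time-$t_1$ slice that lies in a fixed ball comes from the part of $L_k$ in a fixed larger ball. Hence the entire time-$t_1$ slices converge to $S\times\mathbb R^{m-2}$, smoothly on compact subsets of $\mathbb C^m$. They satisfy $|\theta|<\pi/2$, so their gradings converge too.

By assumption, each of these slices starts a flow with surgeries on $[t_1,2]\supset[t_1,t_1+1]$. Proposition 2.2 now gives (2.2) for $S$, contradicting Proposition 3.1(3). ∎

## 5. Proof of Theorem A

We will use the following observation. An isotopy of proper Lagrangian embeddings of $\mathbb R^d$, $d\ge2$, that is stationary off a compact set is induced by a compactly supported Hamiltonian. Indeed, its variation $1$-forms are closed and compactly supported, and $H^1_c(\mathbb R^d)=0$.

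### 5.1 From a plane to the parabola

Let $\Pi=\{x=0\}\subset\mathbb C^2$, oriented by $dy_2\wedge dy_1$. On a graph $x=Df(y)$ over $\Pi$,
$$\Omega=(1-\det D^2f-i\Delta f)\,dy_2\wedge dy_1 .$$
So the graph has $|\theta|<\pi/2$ exactly when $\det D^2f<1$. In polar coordinates $(\rho,\vartheta)$ on $\Pi$, the parabola $P_0$ is the graph with potential $\frac\Lambda3\rho^3\cos3\vartheta$. We will cut off this potential while keeping $\det D^2f<1$.

Choose a smooth positive nonincreasing function $\varkappa$ with $\varkappa=1$ on $[0,1]$ and $\varkappa=\rho^{-3/2}$ for large $\rho$. Define $\gamma$ by $\gamma''=6\rho\varkappa$ and $\gamma(0)=\gamma'(0)=0$. Then $\gamma=\rho^3$ on $[0,1]$.

Since $\varkappa$ is nonincreasing, $2\gamma'\ge\rho\gamma''$. Together with strict convexity, this gives $\gamma<\rho\gamma'\le3\gamma$ for $\rho>0$. Therefore, for $\rho>0$,
$$\det D^2(\gamma\cos3\vartheta)=\gamma''\Big(\frac{\gamma'}\rho-\frac{9\gamma}{\rho^2}\Big)\cos^23\vartheta-9\Big(\Big(\frac\gamma\rho\Big)'\Big)^2\sin^23\vartheta<0. \tag{5.1}$$
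Let $\chi_0$ be a compactly supported cutoff equal to $1$ on the unit disc. For large $R$ put
$$f_R(y)=\frac\Lambda3\,\chi_0(y/R^4)\,R^3\gamma(\rho/R)\cos3\vartheta .$$
This function has compact support and agrees with the potential of $P_0$ for $\rho\le R$. It also satisfies
$$|D^jf_R|\le C_jR^{3/2}\rho^{3/2-j}\qquad(\rho\ge R). \tag{5.2}$$
Where the cutoff acts, $|D^2f_R|\le CR^{-1/2}$. Together with (5.1), this shows that for large $R$ all the graphs $x=sDf_R(y)$, $0\le s\le1$, have $|\theta|<\pi/2$.

*These graphs satisfy bounds on all $|\nabla^jA|$, uniformly in $s$ and $R$.* To see this, put $B=sD^2f_R$. In the coordinates $y$, the metric is $I+B^2\ge I$, and the second fundamental form is the cubic form $\pm sD^3f_R$. The Christoffel symbols are contractions of $sD^3f_R$ with $B(I+B^2)^{-1}=\operatorname{Re}(B+iI)^{-1}$. This function of the symmetric matrix $B$ is bounded, together with all its derivatives. Finally, $D^jf_R$ is uniformly bounded for each $j\ge3$.

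*Moreover, $\sup|H|\to0$ as $R\to\infty$, uniformly in $s$.* Fix $K>1$ and consider three regions.

- On $\{\rho\le R\}$ the potential is harmonic, so $H=0$.
- On $\{R\le\rho\le KR\}$, by (5.1) and scaling, both eigenvalues of $B$ have modulus at least $c_KsR$. So $|A|\le Cs(1+c_K^2s^2R^2)^{-3/2}\le C_K/R$.
- On $\{\rho\ge KR\}$, (5.2) gives $|A|\le CK^{-3/2}$.

Letting $R\to\infty$ and then $K\to\infty$ proves the assertion.

For large $R$, the isotopy $P_s$ takes place inside $\{|y|<R\}$, where the graph of $Df_R$ coincides with $P_0$. So we may first deform $\Pi$ through the graphs of $sDf_R$, and then perform the isotopy $P_s$. After a smooth reparametrisation, this gives an isotopy $Q^R_s$, $0\le s\le1$, of embedded Lagrangians with these properties:

- It starts at $\Pi$, is stationary off a compact set, and has $|\theta|<\pi/2$.
- Each $|\nabla^jA|$ is bounded uniformly in $R$ and $s$.
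- As $R\to\infty$, with $s$ arbitrary, every pointed limit is minimal or congruent to some $P_{s'}$.
- $Q_1^R$ coincides with $P_1$ in $\{|y|<R\}$.

### 5.2 Higher dimensions

If $m=2$, put $\widehat Q_k=Q^k_1$.

For $m\ge3$ we use Lagrangian suspension (see [P]). Parametrise $Q^k_s$ by $\iota_s:\Pi\to\mathbb C^2$, equal to the inclusion for $s=0$ and off a compact set. Let $h_s$ be the compactly supported function with $dh_s=-\omega(\partial_s\iota_s,d\iota_s(\cdot))$. For a smooth compactly supported function $\sigma:\mathbb R^{m-2}\to[0,1]$, consider the map
$$(y,x'')\longmapsto\Big(\iota_{\sigma(x'')}(y),\ \ x''+i\,h_{\sigma(x'')}(y)\,D\sigma(x'')\Big). \tag{5.3}$$
It pulls $\omega$ back to $-d\sigma\wedge d_yh+d\sigma\wedge d_yh=0$. It is an embedding because each $\iota_s$ is one. It agrees with $\Pi\times\mathbb R^{m-2}$ off a compact set.

Take $\sigma=\sigma_0(x''/\ell_k)$, where $\sigma_0$ is fixed and equals $1$ on the unit ball. Call the image $\widehat Q_k$. Replacing $\sigma$ by $t\sigma$, $0\le t\le1$, gives an isotopy from $\Pi\times\mathbb R^{m-2}$ to $\widehat Q_k$.

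For fixed $k$, all derivatives of $\sigma$ tend to zero as $\ell_k\to\infty$. We may therefore choose $\ell_k\ge k$ so large that $|\theta|<\pi/2$ throughout this isotopy. We also require that, on the ball of radius $k$ about each of its points, $\widehat Q_k$ is $1/k$-close in $C^k$ to some $Q^k_s\times\mathbb R^{m-2}$. By §5.1, the submanifolds $\widehat Q_k\subset\mathbb C^m$ then satisfy (H1)–(H3).

### 5.3 Insertion into $L$

Since $\theta(p)=0$, we can choose the Darboux chart $\Upsilon$ of Section 2 so that it identifies $L$ near $p$ with the oriented plane $\Pi\times\mathbb R^{m-2}$. Take $c_k=0$.

The isotopy from this plane to $\widehat Q_k$ is induced by a compactly supported Hamiltonian. For large $\lambda_k$ we transfer it to $M_k$ through the rescaled chart. Let $L_k$ be the resulting image of $L$. For each $k$, choose $\lambda_k\geq k$ so large that:

- the support lies in $B_\delta(p)\subset M$, and the volume measured in $M$ changes by less than $\delta$;
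- the open condition $|\theta|<\pi/2$ holds throughout the isotopy;
- on the $k$-neighbourhood of the support, the structure of $M_k$ is $1/k$-close in $C^k$ to the standard one.

Away from the support, $L_k$ equals $L$. The second fundamental form of $L$ in $M_k$ tends to zero with all its derivatives. So $L_k$ satisfies (H1)–(H3).

By Proposition 4.1, for large $k$ the flow of every Lagrangian near $L_k$ breaks down by time $2$ in $M_k$. In $M$ this is time $2\lambda_k^{-2}<\delta$. Take $L'=L_k$. ∎

## 6. Flow-stable examples

**Lemma 6.1.** *Suppose that $Z(L')\in\mathbb Z[i]$ for every closed oriented immersed Lagrangian $L'\subset M$. If $L$ has $Z(L)=1$, $|\theta|<\pi/2$ and $\operatorname{vol}(L)<2$, then $L$ satisfies both* (S1) *and* (S2).

*Proof.* A decomposition of $L$ gives nonzero Gaussian integers with $Z(L_1)+Z(L_2)=1$. Then $|Z(L_1)|+|Z(L_2)|\ge2$, which gives (S2). One of the two has nonpositive real part. Its phase therefore lies outside $(-\pi/2,\pi/2)$, which gives (S1). ∎

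The proof is purely homological. It applies to any notion of connected sum whose summands have well-defined phases.

We also use hyperkähler rotation. A hyperkähler $4$-manifold with Kähler forms $\omega_1,\omega_2,\omega_3$ and complex structures $I_1,I_2,I_3$ is Calabi–Yau with $\omega=\omega_1$ and $\Omega=\omega_2+i\omega_3$. Its $I_2$-holomorphic curves are the special Lagrangians with $\theta=0$.

### 6.1 Proof of Corollary B

In each case we find $M$ and a connected embedded $L$ as in Lemma 6.1. Since $\int_L\sin\theta=0$, the angle vanishes somewhere. Theorem A, with $\delta<2-\operatorname{vol}(L)$, and Lemma 6.1 then give the required open set.

**(a)** Take $L=\mathbb R^m/\mathbb Z^m$. All periods of $dz_1\wedge\dots\wedge dz_m$ are Gaussian integers.

**(b)** The zero section is special Lagrangian for the Stenzel metric [St], and it generates $H_m(T^*S^m;\mathbb Z)$. Scale the metric so that the zero section has volume $1$.

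**(c)** Let $(e_j,f_j)$, $j=1,2,3$, be standard bases of the three hyperbolic summands of the K3 lattice. Let $\alpha_0$ be a vector of square $-2$ in an $E_8(-1)$ summand. Put
$$\kappa_2=e_2+f_2,\qquad\kappa_3=e_3+f_3,\qquad\gamma=e_2+\alpha_0 .$$
Then $\kappa_2^2=\kappa_3^2=2$, $\gamma^2=-2$, $\gamma\cdot\kappa_2=1$ and $\gamma\cdot\kappa_3=0$.

The lattice $W=\langle\kappa_2,\kappa_3,\gamma\rangle^\perp$ has signature $(1,18)$. The integral vectors orthogonal to $W,\kappa_2,\kappa_3$ are the multiples of $2\gamma-\kappa_2$, which has square $-10$. So each $(-2)$-vector orthogonal to $\kappa_2$ and $\kappa_3$ defines a proper hyperplane in $W\otimes\mathbb R$. These hyperplanes are locally finite in the positive cone. Choose $\kappa_1\in W\otimes\mathbb R$ on a rational ray that avoids them, with $\kappa_1^2=2$.

No $(-2)$-vector is orthogonal to all three $\kappa_j$. By surjectivity of the period map and Yau's theorem [BHPV, Ch. VIII], there is a hyperkähler K3 surface $X$ with $[\omega_j]=\kappa_j$. It is projective for $I_1$, and the periods of $\Omega$ lie in $\mathbb Z[i]$.

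For $I_2$, the class $\gamma$ has type $(1,1)$, square $-2$, and degree $1$ with respect to the integral Kähler class $\kappa_2$. By Riemann–Roch it is effective. Since it has degree $1$, it is represented by a reduced irreducible curve $C$. By adjunction, $C$ is a smooth sphere. Take $L=C$.

**(d)** Keep $X$ and $C$ from (c). The product of the reflections in $\kappa_2$ and $\kappa_3$ is an integral isometry that fixes $[\omega]$ and negates $[\Omega]$. By the Torelli theorem [BHPV, Ch. VIII], it is induced by a holomorphic isometric involution $\iota$. This involution has fixed points, since its Lefschetz number is $20$.

Let $\mathbb T=\mathbb C/\mathbb Z[i]$. Let $M$ be the crepant resolution of $(X\times\mathbb T)/(\iota,-1)$, a simply connected Borcea–Voisin threefold [V]. Give it the holomorphic $3$-form induced by $\Omega\wedge dz$.

The transfer of a class in $H_3(M;\mathbb Z)$ gives an invariant class in $H_3(X\times\mathbb T;\mathbb Z)$ with twice the period. The invariant classes form $(\mathbb Z\kappa_2\oplus\mathbb Z\kappa_3)\otimes H_1(\mathbb T;\mathbb Z)$, and their periods lie in $2\mathbb Z[i]$. So all periods of $M$ lie in $\mathbb Z[i]$.

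The product $L^0=C\times\{\operatorname{Im}z=1/4\}$ embeds in $M$ away from the exceptional divisor $\mathcal E$. It is special Lagrangian for the orbifold metric, and $Z(L^0)=1$.

Consider the Ricci-flat metrics on $M$ in the classes $[\omega_{\rm orb}]-t[\mathcal E]$. As $t\downarrow0$ they converge to the orbifold metric, smoothly on compact subsets of $M\setminus\mathcal E$ [RZ]. Rescale them by factors tending to $1$ so that our fixed $3$-form is normalised. Their Kähler forms are exact near $L^0$. For small $t$, Moser's argument therefore gives a Lagrangian $L$ that is $C^1$-close to $L^0$. It has $Z(L)=1$, small angle, and volume less than $2$. ∎

### 6.2 Proof of Theorem C

Let $(X,I_2)$ be the double cover of $\mathbb P^2$ branched over a very general sextic. Its Picard group is generated by the pull-back $\mathsf H$ of a line. Choose a Ricci-flat Kähler form $\omega_2$ with $\omega_2\cdot\mathsf H=1$, and write the normalised holomorphic $2$-form as $\omega_3+i\omega_1$.

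This form annihilates only those integral classes that lie in $\mathbb Z\mathsf H$. After multiplying it by a generic unit complex number, the same is true of $\omega_1$ alone. So every Lagrangian in $(X,\omega_1)$ has $Z\in\mathbb Z$.

By Lemma 6.1, every Lagrangian in the class $\mathsf H$ with $|\theta|<1$ satisfies (S1) and (S2), since its volume is at most $1/\cos1<2$. We may assume $\delta<1$. Take $P_s$ from Proposition 3.1 for this $\delta$ and $m=2$.

A general sextic has an ordinary flex whose tangent line meets the sextic transversely elsewhere. Move this line in a general pencil. Its preimages $C_t$ are smooth curves in the class $\mathsf H$ for small $t\ne0$, while $C_0$ has a single cusp $p$. In suitable holomorphic coordinates near $p$,
$$C_t=\{w^2-z^3=t\}.$$
On $C_t$ the gradient of $w^2-z^3$ has length at least $c'|t|^{2/3}$. Hence $|A|\le C|t|^{-2/3}$.

Take $t=-\lambda^{-3/2}$ with $\lambda\to\infty$, and dilate $X$ by $\lambda$. The curves then have bounded curvature. Since they are minimal, all derivatives of their curvature are bounded too. In the coordinates $\tilde z=\lambda(z-\lambda^{-1/2})$ and $\tilde w=\lambda w$, their equation is
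$$\tilde w^2=3\tilde z+3\lambda^{-1/2}\tilde z^2+\lambda^{-1}\tilde z^3 .$$
So they converge smoothly on compact sets, with multiplicity one, to a complex parabola in $(T_pX,I_2)$.

Every such parabola is equivalent to $P_0$ under translations, dilations and the group $SU(2)$ preserving the hyperkähler structure. To see this, parametrise it as $\zeta\mapsto\mathbf a\zeta^2+\mathbf b\zeta+\mathbf c$, and shift $\zeta$ so that $\mathbf a\perp\mathbf b$. Rotate $\mathbf a$ and $\mathbf b$ onto the axes of the $I_2$-holomorphic coordinates $(x_1+ix_2,\ y_1-iy_2)$. A diagonal element of $SU(2)$ makes the coefficient of the parabola positive, and a dilation makes it equal to $\Lambda$.

Thus, for suitable $\Upsilon$, $c_k$, $\lambda_k$ and $t_k\to0$, the special Lagrangians $C_{t_k}\subset M_k$ converge to $P_0$ in the rescaled coordinates. In these coordinates, apply the compactly supported Hamiltonian isotopy that induces $P_s$. Call the image of $C_{t_k}$ under it $L_k$.

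Outside the support of the isotopy, $L_k$ is special Lagrangian. On a neighbourhood of the support, $L_k$ converges smoothly to $P_1$. Hence $|\theta|<\delta$ on $L_k$ for large $k$, and (H1)–(H3) hold. Proposition 4.1 completes the proof once $2\lambda_k^{-2}<\delta$. ∎

## References

- [BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.
- [CY] B.-L. Chen, L. Yin, Uniqueness and pseudolocality theorems of the mean curvature flow, *Comm. Anal. Geom.* 15 (2007).
- [F] L. Fu, On the boundaries of special Lagrangian submanifolds, *Duke Math. J.* 79 (1995).
- [G] M. Gromov, *Partial Differential Relations*, Springer, 1986.
- [H] G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, *J. Differential Geom.* 31 (1990).
- [J] D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, *EMS Surv. Math. Sci.* 2 (2015).
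- [LO] J. D. Lotay, G. Oliveira, Special Lagrangians, Lagrangian mean curvature flow and the Gibbons–Hawking ansatz, *J. Differential Geom.* 126 (2024).
- [LSS] J. D. Lotay, F. Schulze, G. Székelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.
- [N] A. Neves, Finite time singularities for Lagrangian mean curvature flow, *Ann. of Math.* 177 (2013).
- [P] L. Polterovich, *The Geometry of the Group of Symplectic Diffeomorphisms*, Birkhäuser, 2001.
- [RZ] W.-D. Ruan, Y. Zhang, Convergence of Calabi–Yau manifolds, *Adv. Math.* 228 (2011).
- [So] J. P. Solomon, The Calabi homomorphism, Lagrangian paths and special Lagrangians, *Math. Ann.* 357 (2013).
- [SS] M. Stolarski, W.-B. Su, Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics, arXiv:2607.03152.
- [St] M. Stenzel, Ricci-flat metrics on the complexification of a compact rank one symmetric space, *Manuscripta Math.* 80 (1993).
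- [STW] W.-B. Su, C.-J. Tsai, A. Wood, Infinite-time singularities of the Lagrangian mean curvature flow, arXiv:2401.02228.
- [Sz] G. Székelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.
- [TY] R. P. Thomas, S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, *Comm. Anal. Geom.* 10 (2002).
- [V] C. Voisin, Miroirs et involutions sur les surfaces K3, *Astérisque* 218 (1993).
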